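\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{titlesec}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\titleformat*{\subsection}{\itshape\mdseries}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathscr O}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\title{Paramodular forms and hyperkähler fourfolds\\ with large second Betti number}
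\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The second Betti number of a compact hyperkähler fourfold is either $23$ or at most $8$. We prove that $b_2=23$ forces the deformation type of the Hilbert square of a K3 surface, that $b_2=8$ does not occur, and that $b_2=7$ forces the Hodge numbers of a generalised Kummer fourfold.
\end{abstract}

\subsection{Introduction.}
Let $X$ be a hyperkähler fourfold, that is, a simply connected compact Kähler manifold of dimension $4$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. Two deformation classes are known. Hilbert squares of K3 surfaces have $(b_2,b_3)=(23,0)$, and generalised Kummer fourfolds have $(b_2,b_3)=(7,8)$. Guan \cite{Guan} showed that for $b_2\ge7$ the only possibilities are
$$(b_2,b_3)=(23,0),\ (8,0),\ (7,8),\ (7,0).$$
Beauville \cite{Beauville} asks whether more of Guan's cases can be excluded, and whether $b_2=23$ determines the deformation type. We prove the following.

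\begin{theorem}\label{A}
A hyperkähler fourfold with $b_2\ge8$ is deformation equivalent to the Hilbert square of a K3 surface.
\end{theorem}

\begin{theorem}\label{B}
A hyperkähler fourfold with $b_2=7$ has $b_3=8$. Hence its Hodge numbers and Chern numbers are those of a generalised Kummer fourfold.
\end{theorem}

\begin{theorem}\label{C}
Let $X$ be a hyperkähler fourfold. If $b_2=6$, then $b_3\in\{0,4,12\}$. If $b_2=5$, then $b_3\in\{0,8,28,36\}$.
\end{theorem}

\subsection{Method of proof.}
We deform $X$ to a very general projective Lagrangian fibration $f:X\to\PP^2$ and restrict it to a general line. The result is a family of $(1,d)$-polarised abelian surfaces whose Hodge bundle has degree $3$. Let $D$ be the number of its singular fibres, each counted with the codimension of the local monodromy invariants in $\HH^1$. The proofs rest on the inequalities
\begin{equation}\label{basic}
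b_2+6\le D\le3k .
\end{equation}
The first holds because the transcendental cohomology of $X$ survives on the line. In the second, $k$ is the weight of a paramodular cusp form whose zeros lie on Humbert surfaces. The Betti numbers of $X$ determine $d$ up to squares, and for most entries of Guan's list there is a form of such small weight that \eqref{basic} fails.

For $b_2=23$, the inequalities give $d=1$ and leave so little room that the associated curves of genus $2$ must form a linear system on a K3 surface. A Brauer group argument then identifies $X$ birationally with a moduli space of twisted sheaves. At no point do we need to describe the fibres of $f$ over special points of the discriminant.

\subsection{Generality.}
Nothing is assumed about the Beauville--Bogomolov lattice or the Fujiki constant. We use recent preprints for two inputs: the existence of Lagrangian fibrations over projective space when $b_2\ge5$ \cite{EM,OAI1,OAI2}, and the absence of multiple fibres in codimension one \cite{KV}. Both enter only through Proposition \ref{model}. We obtain nothing for $b_2\le4$, and we do not determine the deformation type for $b_2=7$.

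\subsection{Context.}
O'Grady \cite{OG} initiated the classification of fourfolds with the same $\HH^2$ and quartic form as a Hilbert square. Debarre, Huybrechts, Macrì and Voisin \cite{DHMV} completed it, by proving that a fourfold with integral classes $l,m$ satisfying $l^4=0$ and $l^2m^2=2$ is of that deformation type. Theorem \ref{A} replaces these hypotheses on the integral cohomology by a bound on $b_2$.

Several of our steps have predecessors. The arithmetic restriction on $d$ appears in \cite{DHMV} and, under hypotheses on the singular fibres, in work of Sawon \cite{Sawon}, who combined it with Guan's bounds. Our treatment of general singular fibres follows Hwang and Oguiso \cite{HO}. The use of a very general transcendental Hodge structure to control the fibres is in the spirit of van Geemen and Voisin \cite{vGV}. Gritsenko \cite{Grit} used cusp forms of small weight to show that most moduli spaces of polarised abelian surfaces are not unirational, and the particular forms we need are due to Gritsenko, Poor and Yuen \cite{GPY}. The construction of a K3 surface from a Lagrangian family of genus $2$ Jacobians is Markushevich's \cite{Marku}; our task is to reach a situation where it applies. The description of twists of such families by Brauer classes is due to Markman \cite{Markman} and Huybrechts and Mattei \cite{HM}.

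\subsection{Plan of paper.}
In \S\ref{s1} we state the results we quote, choose the fibration and the modular forms, and study the monodromy. In \S\ref{s2} we prove \eqref{basic} and deduce Theorems \ref{A} and \ref{B}. Theorem \ref{C} is proved in \S\ref{s3}, which ends with a comment on the cases left open.

\section{General results}\label{s1}

\subsection{Notation.}
We work over $\C$, and singular cohomology has rational coefficients. The Beauville--Bogomolov form is denoted by $q$. For a hyperkähler fourfold we set
$$T=992-4b_2+b_3 .$$
Given a Lagrangian fibration $f:X\to\PP^2$, we write $F=f^*\OO(1)$. We denote by $U\subset\PP^2$ the set of regular values, and by $V$ the variation of Hodge structure $R^1f_*\Q$ on $U$, as well as its stalk at a base point. The letter $\ell$ denotes a general line. Thus $X_\ell=f^{-1}(\ell)$ is smooth, and $\pi_1(\ell^\circ)\to\pi_1(U)$ is surjective, where $\ell^\circ=\ell\cap U$. If $\gamma_t$ is the local monodromy at $t\in\ell$, we put
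$$\delta_t=4-\dim V^{\gamma_t},\qquad D=\sum_{t\in\ell}\delta_t .$$

\subsection{Fourfolds and fibrations.}
The next two theorems collect known results.

\begin{theorem}\label{numbers}
Let $X$ be a hyperkähler fourfold.
\begin{enumerate}
\item \textup{(Salamon, Guan; see \cite{Guan})} The Hodge and Chern numbers of $X$ are determined by $(b_2,b_3)$, the number $b_3$ is divisible by $4$, and $\int_X\sqrt{\mathrm{td}}=T/1152$. If $b_2\ge7$, then $(b_2,b_3)$ is one of the four pairs in the introduction. If $b_2=6$, then $b_3\le16$. If $b_2=5$, then $b_3\le36$.
\item \textup{(Hitchin--Sawon \cite{HS}, Nieper-Wißkirchen \cite{NW})} For every $\alpha\in\HH^2(X)$,
$$\Big(\int_Xc_2\,\alpha^2\Big)^2=384\int_X\sqrt{\mathrm{td}}\cdot\int_X\alpha^4=\frac T3\int_X\alpha^4 .$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{fibrations}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{EM,OAI1}; for the base, \cite{HX,OAI2})} A hyperkähler fourfold with $b_2\ge5$ is deformation equivalent to one with a Lagrangian fibration $f:X\to\PP^2$.
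\item \textup{(Matsushita \cite{Mat1,Mat2,Mat3})} Such a fibration is equidimensional and deforms along the hypersurface of the Kuranishi space on which $F$ stays of type $(1,1)$. If $X$ is projective, then $R^if_*\OO_X\cong\Omega^i_{\PP^2}$.
\item \textup{(Kamenova--Verbitsky \cite{KV}; see also \cite{KOS})} Such a fibration has no multiple fibres in codimension one.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{model}
Every hyperkähler fourfold with $b_2\ge5$ is deformation equivalent to a projective one $X$, with a Lagrangian fibration $f:X\to\PP^2$ and an ample line bundle $L$, such that:
\begin{enumerate}
\item $\HH^2(X)=\Q F\oplus\Q L\oplus M$, where $M$ is a simple Hodge structure with $\sigma\in M_\C$ and $\End(M)=\Q$;
\item $f^*\Gamma$ is reduced and irreducible for every irreducible curve $\Gamma\subset\PP^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a fibred fourfold and take a rational class $L$ close to a Kähler class, so that $q(L)>0$ and $q(L,F)>0$. The nearby deformations on which $F$ and $L$ are both of type $(1,1)$ form a non-empty open subset of the period domain of $M=\langle F,L\rangle^\perp$. They are fibred, and they are projective by Huybrechts' criterion \cite{Huy}. Since $\dim M\ge3$, at a very general point $M$ is the transcendental part of $\HH^2$ and has only scalar Hodge endomorphisms. Replacing $L$ by an ample line bundle gives (1).

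A component $E$ of $f^{-1}(\Gamma)$ dominates $\Gamma$, by equidimensionality. It misses the general fibre, so its class lies in $\Q F$. A multiple of $E$ therefore belongs to some $|nF|$, and is the pull-back of a plane curve. Hence $E=f^{-1}(\Gamma)$ as a set, and Theorem \ref{fibrations}(3) gives (2).
\end{proof}

From now on $X$, $f$, $L$ and $M$ are as in Proposition \ref{model}. We write $(m,md)$ for the type of the polarisation which $L$ induces on a smooth fibre.

\begin{proposition}[cf.\ \cite{Sawon,DHMV}]\label{square}
The integers $d$ and $T$ have the same squarefree part.
\end{proposition}

\begin{proof}
Theorem \ref{numbers}(2) with $\alpha=F$ gives $c_2F^2=0$. Now take $\alpha=L+xF$ and compare the coefficients of $x^2$. Since $L^2F^2=2m^2d$, we find $(c_2LF)^2=m^2dT$.
\end{proof}

\subsection{Paramodular forms.}
The paramodular group $K(d)\subset\mathrm{Sp}_4(\Q)$ is the stabiliser of a lattice $\Lambda$ with an alternating form of type $(1,d)$. It acts on the Siegel space $\mathfrak H_2$ of polarised Hodge structures of weight one on $\Lambda$. A modular form of weight $k$ is an invariant holomorphic section of $\lambda^k$, where $\lambda=\wedge^2\HH^{1,0}$. It is a cusp form if the Fourier expansion of each of its rational translates involves only positive definite matrices. The Hodge norm of a cusp form is bounded and tends to zero at the boundary of the Satake compactification.

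A Humbert surface is the locus in $\mathfrak H_2$ where a given non-zero rational class in the primitive part of $\wedge^2\Lambda_\Q$ is of type $(1,1)$.

\begin{definition}
A pair $(d,k)$ is \emph{admissible} if $K(d)$ has a non-zero cusp form of weight $k$ whose zero set is a union of Humbert surfaces.
\end{definition}

Let $\eta$ be Dedekind's function, let $\vartheta(\tau,z)$ be the odd Jacobi theta function, and put $\vartheta_a=\vartheta(\tau,az)$.

\begin{theorem}[Gritsenko \cite{Grit}; Gritsenko--Poor--Yuen {\cite[\S8]{GPY}}]\label{gpy}
Let $a_i,b_i$ be positive integers, and let $\psi$ be one of the functions
\begin{align*}
&\eta^{3(k-4)}\prod_{i=1}^{12-k}\vartheta_{a_i},&&4\le k\le11,\quad \sum a_i^2=2d,\\
&\prod_{i=1}^3\frac{\vartheta_{a_i}\vartheta_{b_i}\vartheta_{a_i+b_i}}{\eta},&&k=3,\quad\sum(a_i^2+a_ib_i+b_i^2)=d .
\end{align*}
Then $\psi$ is a holomorphic Jacobi form of weight $k$ and index $d$ without constant term. Its Gritsenko lift is a non-zero modular form of weight $k$ for $K(d)$. This lift is a Borcherds product, so its zero set is a union of Humbert surfaces. It is a cusp form if $\psi$ is a Jacobi cusp form.
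\end{theorem}

\begin{corollary}\label{adm}
\leavevmode
\begin{enumerate}
\item For every $d\ge2$ there is an admissible pair $(d,k)$ with $k\le8$.
\item The pair $(d,4)$ is admissible for $d=7,10,15$.
\item The pair $(d,3)$ is admissible for $d=61,62,241,246,247,249,251$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $k\ge5$, the positive power of $\eta$ makes $\psi$ a cusp form. If $d$ is squarefree, then $\psi$ is a cusp form for every $k$. Indeed, $4nd=r^2$ then implies $2d\mid r$, so the Fourier coefficient $c(n,r)$ equals $c(0,0)=0$. All the values of $d$ in (2) and (3) are squarefree.

(1) By Lagrange's theorem, $2d-3$ is a sum of between one and four positive squares. Hence $2d$ is a sum of between four and seven, which gives $5\le k\le8$.

(2) Take $(a_i)=(2,2,1,1,1,1,1,1)$, $(2,2,2,2,1,1,1,1)$ and $(3,3,2,2,1,1,1,1)$.

(3) The form $a^2+ab+b^2$ takes the following values.
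$$\begin{array}{c|cccccccccc}
(a,b)&(1,1)&(1,2)&(2,3)&(2,4)&(2,5)&(2,6)&(1,14)&(7,10)&(1,15)&(9,9)\\\hline
&3&7&19&28&39&52&211&219&241&243
\end{array}$$
It remains to write
\begin{gather*}
61=3+19+39,\quad62=3+7+52,\quad241=3+19+219,\quad246=7+28+211,\\
247=3+3+241,\quad249=3+3+243,\quad251=3+7+241.\qedhere
\end{gather*}
\end{proof}

The next statement will take care of the singular fibres which are not semistable.

\begin{proposition}\label{taylor}
Let $\gamma\in K(d)$ have order $N\in\{3,4,6\}$ and eigenvalues $\zeta,\zeta^{-1},1,1$. Write $\Lambda_\Q=P\oplus P^\perp$, where $P^\perp$ is the fixed space of $\gamma$. Let $Z\subset\mathfrak H_2$ be the surface on which this is a decomposition of Hodge structures. If a non-zero cusp form $\varphi$ of weight $k$ vanishes to order exactly $\mu\ge0$ along $Z$, then $k+\mu>N$.
\end{proposition}

\begin{proof}
Let $\Lambda'=\Lambda\cap P$, and let $\Lambda''$ be the projection of $\Lambda$ to $P$. Then $(\gamma-1)\Lambda''\subset\Lambda'$. So the order of $\Lambda''/\Lambda'$ divides $n=\det(\gamma-1\mid P)$, which is $3,2,1$ for $N=3,4,6$ respectively. If $g\in\mathrm{SL}(\Lambda'')$ satisfies $(g-1)\Lambda''\subset\Lambda'$, then $g\oplus1$ preserves $\Lambda$. Hence the group
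$$G=\{g\in\mathrm{SL}(P):g\oplus1\in K(d)\}$$
contains a conjugate of $\Gamma_1(n)$.

Choose a rational symplectic basis adapted to $P\oplus P^\perp$. In the corresponding coordinates $\left(\begin{smallmatrix}\tau_1&z\\z&\tau_2\end{smallmatrix}\right)$ we have $Z=\{z=0\}$ and
$$\varphi=z^\mu\varphi_\mu(\tau_1,\tau_2)+O(z^{\mu+1}).$$
An element $g\in G$ with lower row $(c,c')$ acts by
$$(\tau_1,z,\tau_2)\mapsto\Big(g\tau_1,\ \frac z{c\tau_1+c'},\ \tau_2-\frac{cz^2}{c\tau_1+c'}\Big),$$
with automorphy factor $c\tau_1+c'$. Thus, for general $\tau_2$, the function $\varphi_\mu(\,\cdot\,,\tau_2)$ is a non-zero modular form of weight $k+\mu$ for $G$. It vanishes at infinity, because $\varphi$ is a cusp form. Since the basis of $P$ was arbitrary, it vanishes at every cusp. The smallest weights of non-zero cusp forms for $\Gamma_1(3)$, $\Gamma_1(2)$ and $\Gamma_1(1)$ are $6$, $8$ and $12$, which exceed $3$, $4$ and $6$ respectively.
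\end{proof}

\subsection{Monodromy.}
We start with the local picture. The first half of the proof below is a special case of the analysis in \cite{HO}.

\begin{proposition}\label{local}
All fibres of $X_\ell\to\ell$ are reduced. The local monodromy at a singular fibre is either a transvection, with $\delta_t=1$, or has order $3$, $4$ or $6$ and eigenvalues $\zeta,\zeta^{-1},1,1$, with $\delta_t=2$.
\end{proposition}

\begin{proof}
By Proposition \ref{model}(2) and the generality of $\ell$, the fibres are generically reduced. They are Cartier divisors in a manifold, so they are reduced.

Let $X_0$ be a singular fibre, and choose local coordinates $(t,y)$ on $\PP^2$ with $\ell=\{y=0\}$. Since $X_\ell$ is smooth, $f^*dy$ has no zeros along $X_0$. The Hamiltonian vector field $\xi$ of $f^*y$ therefore has no zeros there, and it is tangent to the fibres. Straightening $\xi$, we see that $X_\ell\to\ell$ is locally of the form $(x_1,x_2,x_3)\mapsto h(x_1,x_2)$, where $h=0$ is a reduced plane curve.

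Let $R$ be a component of the normalisation of $X_0$. It is a smooth projective surface, to which $\xi$ lifts without zeros. By adjunction, $-K_R$ is the conductor divisor. This divisor is non-zero, because $X_0$ is connected and singular. Every $(-1)$-curve would be tangent to $\xi$ and would contain a zero of it, so $R$ is minimal. Since also $c_2(R)=0$, the surface $R$ is a $\PP^1$-bundle over an elliptic curve.

The components of the conductor are tangent to $\xi$, so none of them is a ruling. The conductor has degree $2$ on a ruling, and so its multiplicities are at most $2$. In terms of the branches $B_i$ of $h=0$ and their delta invariants, this says that
$$2\delta(B_i)+\sum_{j\ne i}B_i\cdot B_j\le2\quad\text{for all }i.$$
The only singularities satisfying this are the node, the cusp, the tacnode and the ordinary triple point. Their Milnor monodromies have only the eigenvalue $1$ and eigenvalues of order $6$, $4$ or $3$. Hence $-1$ is not an eigenvalue on the sheaves of nearby cycles, and so it is not an eigenvalue of the local monodromy $\gamma$ on $V$.

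Now pass to $\C[[t]]$. Since $X_0$ is reduced, there is a section, and the generic fibre is an abelian surface. Let $\mathscr N$ be its Néron model. The smooth locus of our family maps to $\mathscr N$. This map is surjective on special fibres, because every section of $\mathscr N$ gives a section of the family, and sections of a regular model pass through the smooth locus. Some component of $X_0$ thus dominates the identity component of $\mathscr N_0$. The local rings at their generic points are discrete valuation rings of the same field, one dominating the other, so they coincide. The identity component of $\mathscr N_0$ is therefore birational to some $R$, and its abelian quotient has dimension $1$.

Let $r\in\{0,1\}$ be its toric rank. By Grothendieck's orthogonality theorem \cite[Exp.\ IX, 2.4]{SGA}, the space $V^\gamma$ has dimension $2+r$, and the radical of the polarisation on it has dimension $r$. If $r=1$, then $\gamma$ is a transvection. If $r=0$, then $V=P\oplus V^\gamma$, and $\gamma|_P$ is a quasi-unipotent element of $\mathrm{SL}_2(\Q)$ without eigenvalues $\pm1$. It has order $3$, $4$ or $6$.
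\end{proof}

\begin{proposition}\label{global}
We have $V^{\pi_1(U)}=0$ and $(\wedge^2V)^{\pi_1(U)}=\Q L$. The variation of Hodge structure $V$ has only scalar endomorphisms. The Hodge structure $M$ embeds in $\HH^1(\ell,j_*V)$, where $j:\ell^\circ\hookrightarrow\ell$.
\end{proposition}

\begin{proof}
By Deligne's invariant cycle theorem, the invariants come from $\HH^1(X)=0$ and from $\HH^2(X)$. The class $F$ vanishes on a fibre. So does $M$, since it is simple and $\sigma$ vanishes there. This gives the first assertion. It follows that $V$ is a simple variation of Hodge structure, for an orthogonal decomposition would give two independent invariants in $\wedge^2V$.

The form $\sigma$ is non-zero on the threefold $X_\ell$, so $M$ injects into $\HH^2(X_\ell)$. The kernel of restriction to $f^{-1}(\ell^\circ)$ is spanned by divisor classes, so $M$ injects into $\HH^1(\ell^\circ,V)$. Its image lies in $W_2\HH^1(\ell^\circ,V)=\HH^1(\ell,j_*V)$.

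The Leray spectral sequence over $U$ degenerates and is compatible with mixed Hodge structures. Moreover, $W_2\HH^2(f^{-1}(U))$ is the image of $\HH^2(X)$. The class $L$ is non-zero on a fibre, the class $F$ comes from the base, and we have just seen where $M$ lies. Hence $W_2\HH^1(U,V)=M$. The division algebra $\End(V)$ thus maps unitally to $\End(M)=\Q$, so it equals $\Q$.
\end{proof}

\begin{proposition}\label{picard}
A very general fibre of $f$ has Picard number $1$.
\end{proposition}

\begin{proof}
Let $V_5$ be the primitive part of $\wedge^2V$. Let $W\subset V_5$ be the local subsystem of classes which are everywhere of type $(1,1)$. Its rank is at most $3$, and we must show that it is $0$.

The group $\pi_1(U)$ is generated by conjugates of the $\gamma_t$. By Proposition \ref{local}, these have no eigenvalue $-1$ on $V_5$. They act orthogonally on $W$ and on $W^\perp$, so they have determinant $1$ on both.

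If $W$ has rank $1$, it consists of invariants, contrary to Proposition \ref{global}. If it has rank $2$ or $3$, then $W$ or $W^\perp$ has rank $2$, and its determinant gives a non-zero invariant Hodge class in $\wedge^2V_5$. Up to a Tate twist, $\wedge^2V_5\cong\mathfrak{sp}(V)$. We obtain a non-zero traceless endomorphism of $V$, again contrary to Proposition \ref{global}.
\end{proof}

\section{Applications}\label{s2}

\subsection{The basic inequalities.}

\begin{theorem}\label{ineq}
We have $D\ge b_2+6$. If $d=r^2d'$ for some integer $r$, and $(d',k)$ is admissible, then $D\le3k$.
\end{theorem}

\begin{proof}
The sheaf $j_*V$ has Euler characteristic $8-D$. It has no $\HH^0$, by Proposition \ref{global}, and no $\HH^2$, by duality. Hence
$$D-8=\dim\HH^1(\ell,j_*V)\ge\dim M=b_2-2 .$$

The monodromy preserves a lattice $\Lambda=\langle e_1,f_1,e_2,f_2\rangle$ with $\langle e_1,f_1\rangle=1$ and $\langle e_2,f_2\rangle=d$. It also preserves the dual lattice $\Lambda^\sharp$, and so it preserves
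$$\Lambda+(d/r)\Lambda^\sharp=\langle e_1,f_1,e_2/r,f_2/r\rangle,$$
which has type $(1,d')$. A cusp form $\varphi$ witnessing the admissibility of $(d',k)$ therefore pulls back to a section of $\lambda^k$ over $U$. This section is non-zero by Proposition \ref{picard}, and so is its restriction to $\ell^\circ$.

By adjunction, $\omega_{X_\ell/\ell}=f^*\OO_\ell(3)$, so $f_*\omega_{X_\ell/\ell}=\OO_\ell(3)$ extends $\lambda$. It suffices to prove that $\varphi$ extends to a section of $\OO_\ell(3k)$ which vanishes to order at least $\delta_t$ at each singular value $t$.

Take a local coordinate $t$ centred at a singular value, and a local generator $e$ of $f_*\omega_{X_\ell/\ell}$. Write $\varphi=h(t)e^k$. The central fibre is reduced, so it has a point at which the family is smooth. Integrating $e\wedge\bar e$ over the part of $X_t$ near this point shows that the Hodge norm $\|e\|$ is bounded below by a positive constant. Thus $|h|\le C\|\varphi\|$, and $h$ is holomorphic at $0$. Let $\nu$ be its order of vanishing.

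If the local monodromy is a transvection, it has infinite order, so the period point tends to the Satake boundary. Then $\|\varphi\|\to0$, and $\nu\ge1$.

Otherwise the local monodromy $\gamma$ has order $N\in\{3,4,6\}$. Put $t=s^N$. The period map lifts to a holomorphic map $\Pi$ from the whole $s$-disc to $\mathfrak H_2$. The point $\Pi(0)$ is fixed by $\gamma$, so it lies on the surface $Z$ of Proposition \ref{taylor}. Let $e_0$ be the pull-back by $\Pi$ of a frame of $\lambda$, and write $e_0=u(s)e$. The function $u$ is bounded, hence holomorphic.

The section $e$ is invariant under deck transformations. On the other hand, $\gamma$ acts on the fibre of $\lambda$ at $\Pi(0)$ by $\zeta^{\pm1}\ne1$. Hence $u(0)=0$. Now $h(s^N)=\varphi(\Pi(s))\,u(s)^k$, where $\varphi$ is expressed in the chosen frame. By Proposition \ref{taylor},
$$N\nu\ge\mu+k>N,$$
so $\nu\ge2$. In both cases $\nu\ge\delta_t$.
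\end{proof}

\begin{remark}
For $d=3$, the form $\eta^6\vartheta^6$ gives $D\le18$. This is the degree of the discriminant of a general Lagrangian fibration of generalised Kummer type.
\end{remark}

\subsection{Second Betti number $7$ or $8$.}

\begin{theorem}\label{seveneight}
There is no hyperkähler fourfold with $(b_2,b_3)=(8,0)$ or $(7,0)$.
\end{theorem}

\begin{proof}
In the first case $T=960=8^2\cdot15$. By Proposition \ref{square} we may take $d'=15$ in Theorem \ref{ineq}. The pair $(15,4)$ is admissible, so $14\le D\le12$, which is absurd.

In the second case $T=964=2^2\cdot241$. The pair $(241,3)$ is admissible, so $13\le D\le9$, which is again absurd.
\end{proof}

Together with Theorem \ref{numbers}(1), this proves Theorem \ref{B} and reduces Theorem \ref{A} to the case $b_2=23$.

\subsection{Second Betti number $23$.}
Suppose that $b_2=23$, and let $K=\C(\PP^2)$. The generic fibre $X_K$ is a torsor under its Albanese surface $A$. We first identify $A$, following \cite{Marku}, and then the torsor.

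\begin{proposition}\label{k3}
There is a K3 surface $S$ with $\Pic S=\Z H$ and $H^2=2$, and an identification $\PP^2=|H|$, such that $A$ is the Jacobian of the generic member of $|H|$.
\end{proposition}

\begin{proof}
We have $D\ge29$. If $d\ge2$, then Corollary \ref{adm}(1) and Theorem \ref{ineq} give $D\le24$. Hence $d=1$, and $A$ is principally polarised. By Proposition \ref{picard} it is geometrically indecomposable. In genus $2$ the Torelli map is an open immersion of stacks, so $A$ is the Jacobian of a curve $C$ over $K$.

Spread $C$ out over a dense open subset of $U$ and restrict it to $\ell$. Let $g:Y\to\ell$ be the relatively minimal smooth model of this family. Both $R^1g_*\OO_Y$ and $R^1f_*\OO_{X_\ell}$ are the lower canonical extension of $\mathrm{gr}^0_FV$, by \cite[Theorem 2.6]{Kol}. The sheaves $R^if_*\OO_X$ are locally free, so they commute with base change. Theorem \ref{fibrations}(2) and duality give
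$$E:=g_*\omega_{Y/\ell}=\mathscr T_{\PP^2}|_\ell ,$$
which has degree $3$.

We recall the structure of genus $2$ fibrations \cite{Hor,CP}. One has $K_{Y/\ell}^2=2\deg E+\sum_th_t$ with integers $h_t\ge0$, and $h_t=0$ if the fibre $Y_t$ is $2$-connected. If all the $h_t$ vanish, then the relative canonical model is a double cover of $\PP(E)$. In that case the binary sextic defining the generic fibre extends to a global section of $\Sym^6E\otimes(\det E)^{-2}$.

Let $n_t$ be the number of components of $Y_t$. Since $b_1(Y_t)=4-\delta_t$, the Euler number of $Y_t$ exceeds that of a smooth fibre by $\delta_t+n_t-1$. Noether's formula becomes
$$D+\sum_t(n_t-1)+\sum_th_t=10\deg E=30 .$$
A genus $2$ fibration has no multiple fibres, so an irreducible fibre is integral, and hence $2$-connected. A fibre with $h_t>0$ would therefore contribute at least $2$ to the two sums together. Since $D\ge29$, all the $h_t$ vanish.

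The binary sextic of $C$ is a rational section of
$$\Sym^6\mathscr T_{\PP^2}\otimes(\det\mathscr T_{\PP^2})^{-2}=\Sym^6(\mathscr T_{\PP^2}(-1)).$$
It has no poles on a general line, so it is a global section. The projectivisation of $\mathscr T_{\PP^2}(-1)$ is the incidence variety in $\PP^2\times\PP^{2\vee}$, and its tautological quotient is the pull-back of $\OO_{\PP^{2\vee}}(1)$. Our section is thus a sextic form $w$ on $\PP^{2\vee}$. The curve $C$ is the inverse image of the generic line in the double plane $S=\{y^2=w\}$.

Since $C$ is smooth, $w$ is reduced, and $S$ is normal with trivial dualising sheaf. The line $\ell$ is a pencil of lines in $\PP^{2\vee}$, so $Y$ is birational to $S$. By Proposition \ref{global}, the Hodge structure $M$ occurs in $\HH^2(Y)$. In particular $p_g(Y)>0$, so $S$ has canonical singularities and its minimal resolution is a K3 surface. As $\dim M=21$, this K3 surface has Picard number $1$. Hence $S$ is smooth, and its Picard group is generated by the pull-back $H$ of a line.
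\end{proof}

\begin{theorem}\label{twentythree}
A hyperkähler fourfold with $b_2=23$ is deformation equivalent to the Hilbert square of a K3 surface.
\end{theorem}

\begin{proof}
We keep the notation above. Let $\mathscr C\to\PP^2=|H|$ be the universal curve. It is a $\PP^1$-bundle over $S$, so $\Br(\mathscr C)=\Br(S)$. All its fibres over $\PP^2$ are integral, because $\Pic S=\Z H$.

The field $K$ has cohomological dimension $2$, so $\HH^3(K,\mathbf G_m)=0$. The Hochschild--Serre spectral sequence gives an exact sequence
$$\Br(K)\to\Br(C)\to\HH^1(K,\Pic C_{\bar K})\to0 .$$
Choose $\alpha\in\Br(C)$ lifting the image of the class $[X_K]\in\HH^1(K,\Pic^0C_{\bar K})$. We claim that $\alpha$ can be chosen in $\Br(\mathscr C)$.

The class $\alpha$ is unramified along the divisors of $\mathscr C$ which dominate $\PP^2$. The other prime divisors are the inverse images $\mathscr C_\Gamma$ of the irreducible plane curves $\Gamma$. Let $K_\Gamma$ be the fraction field of the strict henselisation of $\PP^2$ at the generic point of $\Gamma$. By Proposition \ref{model}(2), $X$ has a $K_\Gamma$-point. So over $K_\Gamma$ the class $\alpha$ comes from $\Br(K_\Gamma)=0$.

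The residue of $\alpha$ along $\mathscr C_\Gamma$ is therefore killed by passing to the algebraic closure of $\C(\Gamma)$. Since the generic fibre of $\mathscr C_\Gamma\to\Gamma$ is geometrically integral, this residue is the pull-back of a unique class $\rho_\Gamma\in\HH^1(\C(\Gamma),\Q/\Z)$.

Let $b\in\PP^2$ be a closed point. The generic point of $\mathscr C_b$ has codimension two in $\mathscr C$, so the second residues of $\alpha$ at it add up to zero. The map $\mathscr C\to\PP^2$ is smooth there, and residues commute with smooth pull-back. Hence $\sum_\Gamma\partial_b\rho_\Gamma=0$. By the Artin--Mumford exact sequence for $\PP^2$ \cite[Theorem 1]{AM}, the $\rho_\Gamma$ are the residues of a class in $\Br(K)$. Subtracting it from $\alpha$, we get a class which is unramified on $\mathscr C$. Purity proves the claim.

So $\alpha\in\Br(S)$. The $\alpha$-twisted line bundles on $C$ form a torsor under the Picard scheme of $C$. After changing the sign of $\alpha$ if necessary, its class is the image of $[X_K]$. By the exact sequence
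$$\Z\to\HH^1(K,\Pic^0C_{\bar K})\to\HH^1(K,\Pic C_{\bar K}),$$
one of its components is isomorphic to $X_K$.

This component is the generic fibre of the support map $\mathscr M\to|H|$, where $\mathscr M$ is a moduli space of $\alpha$-twisted sheaves on $S$ with Mukai vector of the form $v=(0,H,s)$. The vector $v$ is primitive, with $v^2=2$. There are no strictly semistable sheaves, because the curves in $|H|$ are integral. Hence $\mathscr M$ is a hyperkähler fourfold deformation equivalent to the Hilbert square of a K3 surface, by \cite{Yosh}; see also \cite{Markman,HM}. It is birational to $X$, and birational hyperkähler manifolds are deformation equivalent \cite{Huy}.
\end{proof}

Theorems \ref{seveneight} and \ref{twentythree} prove Theorem \ref{A}.

\section{Variants}\label{s3}

\subsection{Second Betti number $5$ or $6$.}
Guan's bounds leave fifteen pairs $(b_2,b_3)$ with $b_2\in\{5,6\}$. The forms of weight $3$ remove eight of them.

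\begin{proof}[Proof of Theorem \ref{C}]
The possible values of $T$ and their squarefree parts $d'$ are as follows.
$$\begin{array}{c|ccccccccccc}
T&968&972&976&980&984&988&992&996&1000&1004&1008\\
d'&2&3&61&5&246&247&62&249&10&251&7\\\hline
b_3\text{ if }b_2=6&0&4&8&12&16&&&&&&\\
b_3\text{ if }b_2=5&&0&4&8&12&16&20&24&28&32&36
\end{array}$$
By Theorem \ref{ineq} we have $D\ge11$, so $(d',3)$ cannot be admissible. Corollary \ref{adm}(3) leaves only $d'\in\{2,3,5,7,10\}$. These give the pairs in the statement.
\end{proof}

\subsection{The remaining cases.}
We do not know whether any of the seven surviving pairs occurs. Two of them, $(6,4)$ and $(5,0)$, have the same value of $T$ as a generalised Kummer fourfold. Since such fourfolds exist, no improvement in the weights of the modular forms can exclude these two pairs by way of \eqref{basic}. One would need an analogue of Proposition \ref{k3} for polarisations of type $(1,3)$, which should also bear on the deformation type when $b_2=7$.

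\end{document}
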